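\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{rem}[lem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\title{\sc P\'olya's Conjecture for the Neumann Eigenvalues\\ of Annuli and Spherical Shells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove P\'olya's conjecture for the Neumann Laplacian on every circular annulus and on every
spherical shell. The inequality is strict and holds for all radii, all eigenvalues and all
dimensions $d\geq2$. The proof treats the angular momentum as the spectral parameter and rests on
trace inequalities. It needs neither estimates for Bessel functions nor computer assistance.
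\end{abstract}

\section{Introduction}

Let $d\geq2$ and $0<a<b$, and let
$$\Omega:=\{x\in\R^d\,:\,a<|x|<b\}.$$
We denote by $0=\mu_0<\mu_1\leq\mu_2\leq\dots$ the eigenvalues of the Neumann problem
\begin{equation}
-\Delta U=\mu U\quad\text{in }\Omega,\qquad\partial_nU=0\quad\text{on }\partial\Omega,
\end{equation}
repeated according to multiplicity. With $\omega_d$ the volume of the unit ball, the counting
function and its Weyl term are
$$N(\lambda):=\#\{k\geq0\,:\,\mu_k<\lambda\},\qquad
W(\lambda):=\frac{\omega_d|\Omega|}{(2\pi)^d}\,\lambda^{d/2}.$$
P\'olya's conjecture \cite{polya54} asserts $N(\lambda)\geq W(\lambda)$ for every bounded domain
and every $\lambda>0$, together with the opposite inequality for the Dirichlet problem.
We settle the Neumann conjecture for the domains $\Omega$ above. More precisely,
Theorem \ref{main} states
\begin{equation}\label{polya}
\forall\,\lambda>0\qquad N(\lambda)>W(\lambda).
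\end{equation}

We fix the energy and regard the angular momentum as the eigenvalue of the radial problem.
Then $N(\lambda)$ is, up to rounding, a moment of these eigenvalues, and trace inequalities bound
this moment from below with the sharp constant. However, the rounding causes a loss of the order of
the second Weyl term, and this loss has to be recovered from the boundary condition at every energy.
In the plane, we compare the Neumann problem of angular order $\ell+1$ with a Dirichlet problem of
order $\ell$, reflect the radial problem in the outer circle, and apply Schmincke's inequality.
In higher dimensions, we use traces over trigonometric test functions.

P\'olya \cite{polya61} and Kellner \cite{kellner} proved the conjecture for tiling domains.
Filonov, Levitin, Polterovich and Sher \cite{flpsballs} proved the Dirichlet inequality for all
balls and, with computer assistance, the Neumann inequality for the disc. The Neumann inequality for
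balls in dimensions $d\geq3$ is proved in \cite{li}. Recently, Tang and Wang \cite{twd,twn} obtained
both inequalities for simply connected planar Lipschitz domains. For planar annuli, the Dirichlet
inequality was established in \cite{flpsannuli}, again with computer assistance. We have found no
earlier proof of the Neumann inequality for annuli or shells with arbitrary radii in any dimension.
The conjecture for general domains is not addressed here.

Three of our ideas have classical origins. Counting the bound states of a radial problem by moments
of a one-dimensional one goes back to Glaser, Grosse and Martin \cite{ggm}. Derivatives of Dirichlet
solutions serve as Neumann test functions in \cite{payne,lw}, and traces over trigonometric test
functions are used in \cite{kroger,laptev}.

\section{Definitions and Preliminaries}

As $a$ and $b$ are arbitrary, scaling allows us to assume $\lambda=1$. We write $N:=N(1)$ and
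$W:=W(1)$. All functions are real valued. We put
$$L:=b-a,\qquad\tau:=\frac L\pi,\qquad p:=\frac{d-1}2,\qquad
J:=\int_0^1(1-\xi^2)^p\,d\xi,\qquad f(r):=r^{d-1},$$
and we denote by $m_i$ the mean value of the derivative $f^{(i)}$ over $(a,b)$.
From $|\Omega|=d\omega_dLm_0$, $\omega_d=2\omega_{d-1}J$ and
$d\omega_d\omega_{d-1}=2(2\pi)^{d-1}/(d-1)!$ we get
\begin{equation}\label{weyl}
W=\frac2{(d-1)!}\,\tau Jm_0.
\end{equation}
The inequality $b(b^n-a^n)\leq b^{n+1}-a^{n+1}$, and the Cauchy--Schwarz inequality together with
$ff''=\frac{d-2}{d-1}f'^2$, give
\begin{equation}\label{means}
m_{i+1}\leq\frac{d-i}b\,m_i\quad(0\leq i\leq d-1),\qquad m_0m_2\geq\frac{d-2}{d-1}\,m_1^2.
\end{equation}

For $j\in\Z$ let $\xi_j:=j/\tau$ and $w_j:=(1-\xi_j^2)_+$. For $j\geq1$ and smooth $F$ let
$$[F]_j:=\frac1L\int_a^bF(r)\cos\big(2\xi_j(r-a)\big)\,dr.$$
Two integrations by parts show
\begin{equation}\label{parts}
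[f^{(i)}]_j=\frac{m_{i+2}-[f^{(i+2)}]_j}{4\xi_j^2}.
\end{equation}
All derivatives of $f$ are nonnegative on $(a,b)$. Hence the right hand side of \eqref{parts} is
nonnegative for every $i\geq0$, and inserting this information into \eqref{parts} again yields
\begin{equation}\label{fourier}
0\leq[f^{(i)}]_j\leq\frac{m_{i+2}}{4\xi_j^2}.
\end{equation}

Next, we need some estimates for Riemann sums. For $\sigma>0$ and $n:=\lfloor\sigma\rfloor$ we define
$$\varphi(\sigma):=\sum_{j=0}^n\Big(1-\frac{j^2}{\sigma^2}\Big)-\frac23\sigma
=n+1-\frac{n(n+1)(2n+1)}{6\sigma^2}-\frac23\sigma.$$
This function is continuous, and it is concave between consecutive integers. Expanding the product,
one verifies
\begin{equation}\label{phi}
\varphi(\sigma)=\frac12-\frac1{6\sigma}
+\frac2{3\sigma^2}(\sigma-n)(n+1-\sigma)\Big(\sigma+\frac{2n+1}4\Big)\geq\frac12-\frac1{6\sigma}.
\end{equation}

\begin{lem}\label{riemann}
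Let $\sigma>0$, $n:=\lfloor\sigma\rfloor$ and $0\leq\eta\leq1/4$. Then:
\begin{itemize}
\item[\bf(i)] $\displaystyle\sum_{j\in\Z}\Big(1-\frac{j^2}{\sigma^2}\Big)_+
\geq\frac43\cdot\frac{\sigma^2}{\sigma+1/(3\sigma)}$
\item[\bf(ii)] $\displaystyle F(\sigma):=\varphi(\sigma)
+\frac{\eta^2}3\sum_{j=1}^n\Big(1+\frac{\sigma^2}{j^2}\Big)
-\eta\sum_{j=0}^n\Big(1-\frac{2j^2}{3\sigma^2}\Big)>0$
\end{itemize}
\end{lem}

\begin{proof}
(i) For $\sigma\leq1$ the left hand side equals $1$, while the right hand side is increasing and
equals $1$ at $\sigma=1$. For $\sigma\geq1$ the left hand side is
$2\varphi(\sigma)+\frac43\sigma-1\geq\frac43\sigma(1-\frac1{4\sigma^2})$ by \eqref{phi}, and we have
$(1-\frac1{4\sigma^2})(1+\frac1{3\sigma^2})\geq1$.

(ii) For $\sigma<1$ we have $F(\sigma)=1-\frac23\sigma-\eta>0$. Let $n\geq1$ and
$H_n:=\sum_{j=1}^nj^{-2}<2$. On $[n,n+1)$,
$$F(\sigma)=\Big(1-\frac23\eta\Big)\varphi(\sigma)+\frac{\eta^2}3(n+H_n\sigma^2)
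-\eta\Big(\frac{n+1}3+\frac49\sigma\Big).$$
If we replace $H_n\sigma^2$ by its tangent $H_n(2n\sigma-n^2)$, we obtain a concave function $F_n$
on $[n,n+1]$ with $F_n\leq F$ on $[n,n+1)$ and
$$F_n(n)=F(n),\qquad F_n(n+1)=F(n+1)+\frac\eta3\big(1-(2+H_n)\eta\big)\geq F(n+1).$$
So it is enough to consider integers $\sigma=n\geq1$, for which \eqref{phi} gives
$$F(n)=\frac12-\frac1{6n}-\Big(\frac{7n}9+\frac23-\frac1{9n}\Big)\eta+\frac{n+n^2H_n}3\,\eta^2.$$
The polynomials $F(1)=\frac13-\frac43\eta+\frac23\eta^2$ and
$F(2)=\frac5{12}-\frac{13}6\eta+\frac73\eta^2$ decrease on $[0,\frac14]$, and at $\eta=\frac14$ they
take the values $\frac1{24}$ and $\frac1{48}$. The polynomial
$F(3)=\frac49-\frac{80}{27}\eta+\frac{61}{12}\eta^2$ has no real zero, because
$(\frac{80}{27})^2<9<\frac{244}{27}$. For $n\geq4$ we use $H_n+\frac1n\geq\frac{\pi^2}6>\frac32$ and get
$$F(n)\geq\frac{11}{24}-\frac{17}{18}\,n\eta+\frac12(n\eta)^2>0,$$
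because $(\frac{17}{18})^2<\frac{11}{12}$.
\end{proof}

For $d\geq4$, i.e., $p\geq3/2$, we shall apply Lemma \ref{riemann} through an average. Let $\E$ denote
integration with respect to the probability measure $p(p-1)y(1-y)^{p-2}\,dy$ on $(0,1)$. Under $\E$
we always put $\sigma:=\tau\sqrt y\leq\tau$. Direct integration gives, for $j\geq0$,
\begin{equation}\label{mix}
w_j^p=\E\Big(1-\frac{j^2}{\sigma^2}\Big)_+,\qquad
p\,\xi_j^2w_j^{p-1}=\E\Big(\frac{j^2}{\sigma^2}\,\mathbf 1_{j\leq\sigma}\Big).
\end{equation}
Moreover,
\begin{equation}\label{moments}
\E\sigma=\frac32\tau J,\qquad\E\sigma^{-1}=\frac d{3\tau^2}\,\E\sigma.
\end{equation}
Indeed, the first formula in \eqref{mix} holds for real $j>0$ as well, and integrating it over $j$
yields $\E\sigma$. The second formula in \eqref{moments} is the relation
$\mathrm B(\frac32,p-1)=\frac d3\,\mathrm B(\frac52,p-1)$ for the Beta function.

\section{Functional Analytical Tools}

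We rely on two known inequalities. The first one is due to Schmincke \cite{schmincke}, see also
\cite{ggm}. The second one is due to Lieb and Thirring \cite{lt}, see also \cite{araki}.

\begin{lem}\label{known}
The following holds:
\begin{itemize}
\item[\bf(i)] Let $V\geq0$ be bounded, piecewise continuous and compactly supported, and let
$-\kappa_i^2$, $\kappa_i>0$, be the negative eigenvalues of $-d^2/dt^2-V$ in $L^2(\R)$. Then
$$\sum_i\kappa_i\geq\frac14\int_\R V\,dt.$$
\item[\bf(ii)] Let $A$ and $R$ be bounded nonnegative operators on a Hilbert space, with $A$ of
finite rank. Then, for all $z\geq1$,
$$\tr\,(R^{1/2}AR^{1/2})^z\leq\tr\,(R^{z/2}A^zR^{z/2}).$$
\end{itemize}
\end{lem}

Jumps of $V$ cause no difficulty in (i). The left hand side is monotone in $V$, so that $V$ may be
approximated from below by smooth potentials.

On $H^1(a,b)$ we consider the quadratic form and the weighted norm
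$$B(u):=\int_a^b(u^2-u'^2)\,r^{d-1}dr,\qquad\|u\|^2:=\int_a^bu^2\,r^{d-3}dr.$$
The eigenvalues of $B$ with respect to this norm are
\begin{equation}\label{maxmin}
\Lambda_j:=\max_{\substack{X\subset H^1(a,b)\\\dim X=j}}\;\min_{0\neq u\in X}\frac{B(u)}{\|u\|^2},
\qquad j\geq1.
\end{equation}
Replacing $H^1(a,b)$ by $H^1_0(a,b)$ defines the Dirichlet eigenvalues $\Lambda_j^D$. We have
$\Lambda_j^D\leq\Lambda_j\leq b^2$ and $\Lambda_j\to-\infty$.

\begin{lem}\label{trace}
Let $d\geq4$. Let $v_1,\dots,v_n\in H^1(a,b)$ be orthonormal in the unweighted space $L^2(a,b)$, and
let $t_1,\dots,t_n\geq0$. Then there exist numbers $s_1\geq\dots\geq s_n\geq0$ such that
\begin{align}
\sum_{i=1}^nt_i^{p-1}B(v_i)&\leq\sum_{j=1}^ns_j^{2p-2}\Lambda_j,\label{trace1}\\
\forall\,\theta\geq2p-2\qquad
\sum_{j=1}^ns_j^\theta&\leq\sum_{i=1}^nt_i^{\theta/2}\int_a^br^\theta v_i^2\,dr.\label{trace2}
\end{align}
If all $v_i$ belong to $H^1_0(a,b)$, then $\Lambda_j$ may be replaced by $\Lambda_j^D$.
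\end{lem}

\begin{proof}
Let $\langle\cdot,\cdot\rangle$ be the inner product belonging to $\|\cdot\|$, and let
$\Gamma:=\sum_it_i^{p-1}\langle\cdot,v_i\rangle v_i$. The span of the $v_i$ has a
$\langle\cdot,\cdot\rangle$-orthonormal basis of eigenvectors $e_j$ of $\Gamma$. We write the
eigenvalues, in decreasing order, as $s_j^{2p-2}$. Then
$$\sum_it_i^{p-1}B(v_i)=\sum_js_j^{2p-2}B(e_j).$$
By Ky Fan's principle, $\sum_{j\leq l}B(e_j)\leq\sum_{j\leq l}\Lambda_j$ for every $l\leq n$, and
summation by parts gives \eqref{trace1}. The same argument works in $H^1_0(a,b)$.

Let $R$ be the multiplication by $r^{d-3}=r^{2p-2}$. Then $R^{1/2}$ maps the weighted space unitarily
onto $L^2(a,b)$. It transforms $\Gamma$ into $R^{1/2}AR^{1/2}$, where $Av_i=t_i^{p-1}v_i$ and $A$
vanishes on the $L^2(a,b)$-orthogonal complement of the $v_i$. Now \eqref{trace2} is
Lemma \ref{known} (ii) with $z=\theta/(2p-2)$.
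\end{proof}

\section{The Radial Problem}

The number $N$ is the Morse index of the form $\int_\Omega(|\nabla U|^2-U^2)$ on $H^1(\Omega)$.
This form splits over spherical harmonics. For $U=u(r)Y$ with a normalized spherical harmonic $Y$ of
degree $\ell$, it equals
$$\ell(\ell+d-2)\|u\|^2-B(u).$$
Thus $Y$ contributes one negative direction for each $j$ with $\Lambda_j>\ell(\ell+d-2)$. We define
$$k_j:=\min\{k\in\Z\,:\,k\geq0,\ k(k+d-2)\geq\Lambda_j\},$$
so that the index $j$ contributes the dimension of the space of all spherical harmonics of degree
less than $k_j$. For $d=2$ this gives
\begin{equation}\label{count2}
N=\sum_j(2k_j-1)_+.
\end{equation}
For $d\geq3$ we put $\Pi(k):=k(k+1)\cdots(k+d-2)$ and
\begin{equation}\label{P}
P(k):=\frac{\Pi(k)+\Pi(k-1)}2=\Big(k+\frac{d-3}2\Big)\,k(k+1)\cdots(k+d-3).
\end{equation}
The spherical harmonics of degree less than $k$ span a space of dimension
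$\binom{k+d-2}{d-1}+\binom{k+d-3}{d-1}=2P(k)/(d-1)!$. By \eqref{weyl}, the inequality $N>W$ is
therefore equivalent to
\begin{equation}\label{goal}
\sum_jP(k_j)>\tau Jm_0.
\end{equation}

The test function $u=1$ shows $\Lambda_1>0$, and the test function $u=r$ shows
$\Lambda_1\geq\frac d{d+2}b^2-1$. Hence
\begin{equation}\label{first}
k_1\geq1,\qquad b^2\leq\Big(1+\frac2d\Big)\big(k_1(k_1+d-2)+1\big).
\end{equation}
Our further test functions are the $L^2(a,b)$-orthonormal cosines $u_0:=L^{-1/2}$ and
$u_j:=(2/L)^{1/2}\cos(\xi_j(r-a))$, $j\geq1$. We have $B(u_0)=m_0$ and
$\int_a^bf^{(i)}u_0^2\,dr=m_i$, and for $j\geq1$
\begin{equation}\label{cos}
B(u_j)=(1-\xi_j^2)m_0+(1+\xi_j^2)[f]_j,\qquad\int_a^bf^{(i)}u_j^2\,dr=m_i+[f^{(i)}]_j.
\end{equation}
The corresponding sines belong to $H^1_0(a,b)$. They satisfy \eqref{cos} with the opposite sign in
front of each bracket $[\,\cdot\,]_j$.

The next lemma gains one unit of angular momentum. It concerns the radial equation
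\begin{equation}\label{ode}
u''+\frac{d-1}r\,u'+\Big(1-\frac{\ell(\ell+d-2)}{r^2}\Big)u=0
\end{equation}
for a real parameter $\ell\geq0$.

\begin{lem}\label{ladder}
Let $u$ solve \eqref{ode} with $u(a)=1$ and $u'(a)=\ell/a$. If $u$ has at least $j\geq1$ zeros in
$(a,b]$, then $k_j\geq\ell+1$.
\end{lem}

\begin{proof}
Since $k_j$ is nonincreasing in $j$, we may assume that $z_1<\dots<z_j$ are all zeros of $u$ in
$(a,b]$. The function
$$v:=u'-\frac\ell r\,u=r^\ell(r^{-\ell}u)'$$
satisfies
\begin{equation}\label{vprime}
v(a)=0,\qquad v'=-u-\frac{\ell+d-1}r\,v.
\end{equation}
Eliminating $u$, we see that $v$ is a nontrivial solution of \eqref{ode} with $\ell+1$ in place of
$\ell$. We put $y_1:=a$. By Rolle's theorem, $v$ has zeros $y_i\in(z_{i-1},z_i)$ for $2\leq i\leq j$.

If $v$ has a zero in $(z_j,b]$, we call it $y_{j+1}$. Otherwise we put $y_{j+1}:=b$. In this second
case, $v(z_j)=u'(z_j)\neq0$ implies $uv\geq0$ on $[z_j,b]$, and then \eqref{vprime} gives
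$v(b)v'(b)\leq0$.

In both cases, the functions $v_i:=v\,\mathbf 1_{[y_i,y_{i+1}]}$, $1\leq i\leq j$, are nonzero
elements of $H^1(a,b)$ whose supports do not overlap. Integration by parts yields
$$B(v_i)-(\ell+1)(\ell+d-1)\|v_i\|^2=-\big[r^{d-1}vv'\big]_{y_i}^{y_{i+1}}\geq0.$$
By \eqref{maxmin} we get $\Lambda_j\geq(\ell+1)(\ell+d-1)$, and hence $k_j\geq\ell+1$.
\end{proof}

\begin{rem}\label{dirichlet}
Let $\Lambda_j^D>0$, and write $\Lambda_j^D=\ell(\ell+d-2)$ with $\ell>0$. The $j$-th Dirichlet
eigenfunction solves \eqref{ode} and has $j+1$ zeros in $[a,b]$. By Sturm's separation theorem, the
solution $u$ from Lemma \ref{ladder} has $j$ zeros in $(a,b)$. Consequently $k_j-1\geq\ell>0$ and
$$(k_j-1)(k_j+d-3)\geq\Lambda_j^D.$$
\end{rem}

\section{Lower Bounds for the Counting Function}

\subsection{Two Dimensions}

\begin{lem}\label{dim2}
Let $d=2$. Then $N>W$.
\end{lem}

\begin{proof}
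We substitute $r=be^t$ and put $T:=\log(b/a)$. Reflecting in $t=0$, we define the even potential
$$V(t):=b^2e^{-2|t|}\,\mathbf 1_{|t|<T}.$$
Then $\int_\R V\,dt=b^2-a^2=4W$, and in the variable $t$
$$B(u)=\int_{-T}^0(Vu^2-\dot u^2)\,dt,\qquad\|u\|^2=\int_{-T}^0u^2\,dt.$$
The operator $-d^2/dt^2-V$ in $L^2(\R)$ has finitely many negative eigenvalues
$-\kappa_1^2<\dots<-\kappa_M^2$, with $M\geq1$. The $i$-th eigenfunction $\psi_i$ has $i-1$ zeros.
It is even for odd $i$ and odd for even $i$. On $(-\infty,-T]$ it is a nonzero multiple of
$e^{\kappa_it}$.

Let $2j-1\leq M$ and $\kappa:=\kappa_{2j-1}$. Every nonzero $\psi$ in the span of
$\psi_1,\psi_3,\dots,\psi_{2j-1}$ is even, so that
$$\int_{-\infty}^0\big(\dot\psi^2+(\kappa^2-V)\psi^2\big)\,dt\leq0.$$
The part of this integral over $(-\infty,-T)$ is strictly positive, because the exponentials
$e^{\kappa_it}$ are linearly independent. Hence the restriction of $\psi$ to $(-T,0)$ satisfies
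$B(\psi)>\kappa^2\|\psi\|^2$. In particular, these restrictions form a space of dimension $j$.
By \eqref{maxmin} we obtain $\Lambda_j>\kappa^2$, and thus
\begin{equation}\label{even}
k_j>\kappa_{2j-1}.
\end{equation}

Now let $2j\leq M$. The odd function $\psi_{2j}$ has $j$ zeros in $(-T,0]$. As a function of
$r\in[a,b]$, it is a multiple of the solution $u$ from Lemma \ref{ladder} with $\ell=\kappa_{2j}$.
Therefore
\begin{equation}\label{odd}
k_j-1\geq\kappa_{2j}.
\end{equation}
If $M$ is odd, we put $\kappa_{M+1}:=0$. Then \eqref{odd} holds for $2j=M+1$ as well, since $k_j$ is
a positive integer by \eqref{even}. Adding \eqref{even} and \eqref{odd}, and using \eqref{count2} and
Lemma \ref{known} (i), we arrive at
\[N>\sum_{i=1}^M\kappa_i\geq\frac14\int_\R V\,dt=W.\qedhere\]
\end{proof}

\subsection{Three Dimensions}

For $d=3$, the norm $\|\cdot\|$ is the unweighted one, and we have
$$N=\sum_jk_j^2,\qquad W=\frac23\tau m_0,\qquad[f]_j=\frac1{2\xi_j^2}.$$

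\begin{lem}\label{dim3}
Let $d=3$. Then $N>W$.
\end{lem}

\begin{proof}
First, let $\tau<1$. If $k_1=1$, then $b^2\leq5$ by \eqref{first}, and $W\leq2b^3/(9\pi)<1\leq N$.
If $k_1\geq2$, then
$$N\geq k_1^2\geq\frac23k_1(k_1+1)\geq\frac23B(u_0)=\frac23m_0>W.$$

Next, let $\tau\geq1$ and $n:=\lfloor\tau\rfloor$. We use the Cauchy--Schwarz inequality, Ky Fan's
principle, \eqref{cos} and finally \eqref{phi} to get
\begin{align*}
N+\sqrt{(n+1)N}&\geq\sum_{j=1}^{n+1}k_j(k_j+1)\geq\sum_{j=0}^nB(u_j)\\
&=W+\varphi(\tau)m_0+\frac12\sum_{j=1}^n\Big(1+\frac{\tau^2}{j^2}\Big)
\geq W+\frac{m_0}3+\frac{n+\tau^2}2.
\end{align*}
Here $n+\tau^2\geq(n+1)\tau$, because $(\tau-n)(\tau-1)\geq0$. Moreover, $m_0\geq L^2/3$ implies
$m_0/3>\tau^2\geq(n+1)\tau/2$. So the inequality between the arithmetic and the geometric mean is
strict and gives
$$\frac{m_0}3+\frac{(n+1)\tau}2>\sqrt{\frac23(n+1)\tau m_0}=\sqrt{(n+1)W}.$$
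We have shown $N+\sqrt{(n+1)N}>W+\sqrt{(n+1)W}$, that is, $N>W$.
\end{proof}

\subsection{Higher Dimensions}

Let $d\geq4$. We distinguish three regimes by means of the outer radius $b$ and of
$$\eps:=\frac{(d-2)(d-3)\tau^2}{4b^2},$$
which measures the relative thickness of the shell. As $\tau<b/\pi$, we always have
\begin{equation}\label{epsbound}
\eps<\frac{(d-2)(d-3)}{4\pi^2}.
\end{equation}
For small shells, the first radial eigenvalue suffices.

\begin{lem}\label{small}
Let $d\geq4$ and $b\leq2d$. Then $N>W$.
\end{lem}

\begin{proof}
We first note
\begin{equation}\label{const}
\frac J\pi\Big(1+\frac2d\Big)^p<0.35.
\end{equation}
Indeed, for $d=4,\dots,9$ we have
$J=\frac{3\pi}{16},\frac8{15},\frac{5\pi}{32},\frac{16}{35},\frac{35\pi}{256},\frac{128}{315}$,
and the left hand side is less than $0.345$, $0.333$, $0.321$, $0.310$, $0.299$, $0.289$,
respectively. For $d\geq10$ we have $J\leq\frac{63\pi}{512}$, and the left hand side is less than
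$\frac{63}{512}e<0.335$.

Let $k:=k_1$ and $K:=k(k+d-2)+1$. By \eqref{first} and \eqref{const},
$$\tau Jm_0\leq\frac J\pi\cdot\frac{b^d}d<0.35\,\frac bd\,K^p.$$
Since $(k+i)(k+d-2-i)\geq K$ for $1\leq i\leq d-3$, formula \eqref{P} gives
$$P(k)\geq qK^p,\qquad q:=\frac{k(2k+d-3)}{2K}.$$
In view of \eqref{goal}, it remains to check $q\geq0.35\,b/d$.
\begin{itemize}
\item If $k=1$, then $q=\frac{d-1}{2d}\geq\frac38$, and $b^2\leq d+2<d^2$ by \eqref{first}.
\item If $2\leq k\leq d-1$, then $q>\frac12$, and $b^2\leq(1+\frac2d)(2d^2-5d+4)<2d^2$ by
\eqref{first}. Note that $0.35\sqrt2<\frac12$.
\item If $k\geq d$, then $k(3k-2d-1)\geq12>7$, which means $q>0.7$. Here we use $b\leq2d$.\qedhere
\end{itemize}
\end{proof}

In the two remaining regimes we apply Lemma \ref{trace} to the cosines $u_j$, $0\leq j\leq\tau$, with
the weights $w_j$. By \eqref{cos}, we have for $j\geq1$
\begin{equation}\label{term}
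p\,w_j^{p-1}B(u_j)-(p-1)w_j^p\int_a^bfu_j^2\,dr=w_j^pm_0+g_j[f]_j,\qquad
g_j:=w_j^p+2p\,\xi_j^2w_j^{p-1}.
\end{equation}
For $j=0$ the left hand side equals $m_0$. For thick shells, we cancel the terms $g_j[f]_j$ against
those of the sines.

\begin{lem}\label{thick}
Let $d\geq4$ and $\eps>\frac d{3(d-1)}$. Then $N>W$.
\end{lem}

\begin{proof}
By \eqref{epsbound}, the assumption forces $d\geq7$. We put $c_i:=i(d-2-i)$ for $0\leq i\leq d-2$ and
$$c:=\frac12\sum_ic_i=\frac{(d-1)(d-2)(d-3)}{12}.$$
Then $c_i\leq(d-2)^2/4\leq c$, and hence $\sum_{i<l}c_ic_l=2c^2-\frac12\sum_ic_i^2\geq c^2$.
If $0<\Lambda\leq b^2$ and if $k\geq0$ satisfies $k(k+d-2)\geq\Lambda$, it follows that
$$\Pi(k)^2=\prod_{i=0}^{d-2}\big(k(k+d-2)+c_i\big)
\geq\Lambda^{2p}\prod_{i=0}^{d-2}\Big(1+\frac{c_i}{b^2}\Big)
\geq\Lambda^{2p}\Big(1+\frac c{b^2}\Big)^2.$$
We use this with $k=k_j$ for the positive $\Lambda_j$ and, by Remark \ref{dirichlet}, with $k=k_j-1$
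for the positive $\Lambda_j^D$. Then \eqref{P} yields
\begin{equation}\label{thick1}
2\sum_jP(k_j)\geq\Big(1+\frac c{b^2}\Big)\sum_j\big((\Lambda_j)_+^p+(\Lambda_j^D)_+^p\big).
\end{equation}

Young's inequality reads $\Lambda_+^p\geq p\,s^{2p-2}\Lambda-(p-1)s^{2p}$ for $s\geq0$. Together with
Lemma \ref{trace} for $\theta=2p$ and with \eqref{term}, it gives
$$\sum_j(\Lambda_j)_+^p\geq m_0+\sum_{j\geq1}\big(w_j^pm_0+g_j[f]_j\big).$$
In the same way, the sines give
$$\sum_j(\Lambda_j^D)_+^p\geq\sum_{j\geq1}\big(w_j^pm_0-g_j[f]_j\big).$$
The two right hand sides add up to $m_0\sum_{j\in\Z}w_j^p$. By \eqref{mix},
Lemma \ref{riemann} (i), the Cauchy--Schwarz inequality and \eqref{moments},
$$\sum_{j\in\Z}w_j^p\geq\frac43\,\E\,\frac{\sigma^2}{\sigma+1/(3\sigma)}
\geq\frac43\cdot\frac{(\E\sigma)^2}{\E\sigma+\frac13\E\sigma^{-1}}
=\frac{2\tau J}{1+d/(9\tau^2)}.$$
The assumption on $\eps$ says precisely that $c/b^2>d/(9\tau^2)$. Thus \eqref{thick1} implies
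\eqref{goal}.
\end{proof}

For thin shells we work with the cosines alone, and the terms $g_j[f]_j$ help to compensate for the
rounding. We need the following variant of Young's inequality.

\begin{lem}\label{young}
Let $d\geq4$. Then, for all $k\geq0$ and $s\geq0$,
$$P(k)\geq G(s):=p\,s^{2p-2}k(k+d-2)-(p-1)s^{2p}-p\,s^{2p-1}.$$
\end{lem}

\begin{proof}
Pairing the factors in \eqref{P} shows $P(k)\geq\big(k(k+d-3)\big)^p$. For $s\geq k$, Young's
inequality therefore gives
$$G(s)\leq p\,s^{2p-2}k(k+d-3)-(p-1)s^{2p}\leq P(k).$$
For $0<s\leq k$ we have $k(k+d-2)-s^2\geq(d-2)s$, so that
$$G'(s)=p\,s^{d-4}\Big((d-3)\big(k(k+d-2)-s^2\big)-(d-2)s\Big)\geq0.$$
Hence $G(s)\leq G(k)\leq P(k)$ on $[0,k]$.
\end{proof}

\begin{lem}\label{thin}
Let $d\geq4$, $b\geq2d$ and $\eps\leq\frac d{3(d-1)}$. Then $N>W$.
\end{lem}

\begin{proof}
We combine Lemma \ref{young} with Lemma \ref{trace} for $\theta=2p$ and $\theta=2p-1$. Since
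$p\,r^{2p-1}=f'/2$, we obtain from \eqref{cos} and \eqref{term}
\begin{equation}\label{thin1}
\sum_jP(k_j)\geq\sum_{j\geq0}\Big(w_j^pm_0-\frac12w_j^{p-1/2}m_1\Big)+\sum_{j\geq1}R_j,\qquad
R_j:=g_j[f]_j-\frac12w_j^{p-1/2}[f']_j.
\end{equation}
We put $\eta:=m_1/(2m_0)$. By \eqref{means}, $\eta\leq d/(2b)\leq1/4$. Moreover,
$\sqrt{1-\xi^2}\leq1-\xi^2/2$ for $|\xi|\leq1$ gives
\begin{equation}\label{half}
w_j^{p-1/2}\leq w_j^p+\frac12\xi_j^2w_j^{p-1}\leq g_j.
\end{equation}

Let $j\geq1$, so that $\xi_j\geq1/\tau$. From \eqref{parts}, \eqref{fourier} and \eqref{means} we get
$$[f]_j\geq\frac1{4\xi_j^2}\Big(m_2-\frac{m_4}{4\xi_j^2}\Big)\geq(1-\eps)\frac{m_2}{4\xi_j^2},\qquad
[f']_j\leq\frac{d-2}b\cdot\frac{m_2}{4\xi_j^2},\qquad
\frac{m_2}4\geq\frac{d-2}{d-1}\,\eta^2m_0.$$
We claim
\begin{equation}\label{third}
\frac{d-2}{d-1}\Big(1-\eps-\frac{d-2}{2b}\Big)\geq\frac13.
\end{equation}
For $d=4,5$ the first factor is at least $\frac23$. The second one is at least $\frac12$, because
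$\eps<\frac14$ by \eqref{epsbound}. For $d\geq6$ the first factor is at least $\frac45$, and the
second one is at least
$$1-\frac d{3(d-1)}-\frac{d-2}{4d}=\frac5{12}+\frac1{2d}-\frac1{3(d-1)}\geq\frac5{12}.$$
This proves \eqref{third}. Together with \eqref{half}, it yields
$R_j\geq\frac13\eta^2m_0\,g_j/\xi_j^2$. Hence \eqref{thin1} implies
\begin{equation}\label{thin2}
\frac1{m_0}\sum_jP(k_j)-\tau J\geq\Big(\sum_{j\geq0}w_j^p-\tau J\Big)
+\frac{\eta^2}3\sum_{j\geq1}\frac{g_j}{\xi_j^2}-\eta\sum_{j\geq0}w_j^{p-1/2}.
\end{equation}

By \eqref{mix} and \eqref{moments}, the first term on the right hand side equals $\E\varphi(\sigma)$.
For the second term we use \eqref{mix} and $\sigma\leq\tau$, and for the third one we use
\eqref{half}, \eqref{mix} and $p\geq3/2$. This gives
$$\frac{g_j}{\xi_j^2}=\frac{\tau^2}{j^2}\,\E\Big(\Big(1+\frac{j^2}{\sigma^2}\Big)\mathbf 1_{j\leq\sigma}\Big)
\geq\E\Big(\Big(1+\frac{\sigma^2}{j^2}\Big)\mathbf 1_{j\leq\sigma}\Big),\qquad
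w_j^{p-1/2}\leq\E\Big(\Big(1-\frac{2j^2}{3\sigma^2}\Big)\mathbf 1_{j\leq\sigma}\Big).$$
So the right hand side of \eqref{thin2} is at least $\E F(\sigma)$, which is positive by
Lemma \ref{riemann} (ii). This is \eqref{goal}.
\end{proof}

\section{P\'olya's Inequality}

Lemmas \ref{dim2} and \ref{dim3} cover the dimensions $d=2$ and $d=3$. For $d\geq4$, every pair of
radii satisfies the assumptions of at least one of the Lemmas \ref{small}, \ref{thick} and \ref{thin}.
Undoing the scaling, we obtain \eqref{polya}. If we choose $\lambda$ with $W(\lambda)=k$, then
\eqref{polya} gives $N(\lambda)\geq k+1$, that is, $\mu_k<\lambda$. We have proved our main result.

\begin{theo}\label{main}
Let $d\geq2$, $0<a<b$ and $\Omega=\{x\in\R^d:a<|x|<b\}$. Then $N(\lambda)>W(\lambda)$ for all
$\lambda>0$, and the Neumann eigenvalues of $\Omega$ satisfy
$$\forall\,k\geq1\qquad\mu_k<4\pi^2\Big(\frac k{\omega_d|\Omega|}\Big)^{2/d}.$$
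\end{theo}

\begin{rem}
Together with the Dirichlet result of \cite{flpsannuli}, Theorem \ref{main} shows that both parts of
P\'olya's conjecture hold for every circular annulus in the plane.
\end{rem}

\begin{rem}
By Laptev's product argument \cite{laptev}, the strict Neumann inequality carries over to
$\Omega\times D$ for every bounded Lipschitz domain $D\subset\R^n$, $n\geq1$, and in particular to
hollow circular cylinders. Indeed, for $\gamma\geq1$ the Neumann eigenvalues $\nu_i$ of $D$ satisfy
$$\sum_i(\lambda-\nu_i)_+^\gamma\geq\frac{|D|}{(2\pi)^n}\int_{\R^n}(\lambda-|\xi|^2)_+^\gamma\,d\xi,$$
see \cite{kroger,laptev}. With $\gamma=d/2$, Theorem \ref{main} gives for the counting function of the
product
$$\sum_iN(\lambda-\nu_i)>\frac{\omega_d|\Omega|}{(2\pi)^d}\sum_i(\lambda-\nu_i)_+^{d/2}
\geq\frac{\omega_{d+n}|\Omega\times D|}{(2\pi)^{d+n}}\,\lambda^{(d+n)/2}.$$
\end{rem}

\end{document}
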